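\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage[utf8]{inputenc}

\newtheorem{thm}{Theorem}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{example}{Example}
\newtheorem{conjecture}{Conjecture}

\renewcommand\geq{\geqslant}
\renewcommand\leq{\leqslant}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\smallsetminus}
\newcommand{\step}[1]{\medskip\noindent{\bf #1.}}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Powers of linear forms in many variables]
{The Fr\"oberg--Iarrobino conjecture in every fixed degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix $D$. We prove that in sufficiently many variables any collection of powers of general linear forms, with exponents at least two, has the Hilbert function predicted by Fr\"oberg in all degrees up to $D$. This determines the postulation of general fat points in a fixed degree and large dimension, including the range where the linear spans of the points lie in the base locus. The same Hilbert function follows for every class of forms closed under linear changes of coordinates.
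\end{abstract}
\maketitle

Throughout, $\K$ is an algebraically closed field of characteristic zero, $S=\K[x_1,\ldots,x_n]$, and $S_j$ is the space of forms of degree $j$. Given degrees $d_1,\ldots,d_r$, write
$$\frac{\prod_{i=1}^r(1-t^{d_i})}{(1-t)^n}=\sum_{j\geq0}\chi_jt^j .$$
Put $\chi_j^+=\chi_j$ if $\chi_0,\ldots,\chi_j$ are all positive, and $\chi_j^+=0$ otherwise. R.\,Fr\"oberg~\cite{Fr} showed that the Hilbert function of a quotient by forms of these degrees is lexicographically at least $(\chi_j^+)$, and made the following prediction.

\begin{conjecture}
For general forms $f_i\in S_{d_i}$ one has $\dim (S/(f_1,\ldots,f_r))_j=\chi^+_j$ for all $j$.
\end{conjecture}

It is known for $n\leq3$ \cite{Fr,An} and for $r\leq n+1$ \cite{St}. For forms of one degree $d$, M.\,Hochster and D.\,Laksov~\cite{HL} proved it in degree $d+1$; see \cite{Au,MM} for further cases. M.\,Boij, E.\,Dannetun and S.\,Lundqvist~\cite{BDL} recently reached degree $d+2$ for $d>2$, and degree $2d-1$ for large $n$.

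G.\,Nenashev~\cite{Ne} considered general members of an arbitrary class of forms closed under linear changes of coordinates. He showed that in degree $d+k$ the expression $\max(\dim S_{d+k}-r\dim S_k,0)$ is correct for $r$ outside an interval of length $2\dim S_k$; see also \cite{BC}. For fixed $d,k$ and large $n$ this leaves out the values of $r$ near the transition, and it does not reach the range $k\geq d$, where Koszul relations occur.

The hardest class is that of powers of linear forms, since every other class degenerates to it. A.\,Iarrobino~\cite{Ia} conjectured that such powers have Fr\"oberg's Hilbert function, apart from some values of $r$ close to $n$. By duality~\cite{EI} this is a conjecture on general fat points; see \cite{Ch,BDP}. For double points the answer is the Alexander--Hirschowitz theorem~\cite{AH}, and for bounded multiplicities in a fixed dimension it is known in large degree~\cite{AH2}. Our result treats all multiplicities in a fixed degree.

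\begin{thm}\label{main}
For every $D$ there is $n_0(D)$ with the following property. Let $n\geq n_0(D)$, let $r$ be arbitrary, let $d_1,\ldots,d_r\geq2$, and let $\ell_1,\ldots,\ell_r$ be general linear forms. Then
$$\dim\big(S/(\ell_1^{d_1},\ldots,\ell_r^{d_r})\big)_j=\chi_j^+\qquad\text{for all } j\leq D .$$
\end{thm}

No value of $r$ is excluded. Some restriction on $n$ is necessary, because powers of linear forms, and even certain products of powers, can have a larger Hilbert function \cite{AH,BL,Sha,Wa}. We do not compute $n_0(D)$, and the conjectures for all degrees at once remain open, except in the range of Proposition~\ref{whole} below.

\begin{proposition}\label{classes}
Let $n\geq n_0(D)$, and let $f_1,\ldots,f_r$ be any nonzero forms of degrees $d_i\geq2$. For general $g_1,\ldots,g_r\in GL_n$, the quotient $S/(g_1f_1,\ldots,g_rf_r)$ has dimension $\chi_j^+$ in every degree $j\leq D$. Hence the same holds for general members of any irreducible classes of forms closed under linear changes of coordinates.
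\end{proposition}

This covers general forms, powers of general forms as in the conjecture of L.\,Nicklasson~\cite{Ni}, and the products of powers of linear forms in \cite[Problem~F]{FLOS}.

\begin{proposition}\label{fat}
Let $n\geq n_0(D)$ and $1\leq m_i\leq D-1$. The forms of degree $D$ with multiplicities at least $m_1,\ldots,m_r$ at $r$ general points of $\mathbb P^{n-1}$ form a space of dimension $\chi_D^+$, computed with $d_i=D-m_i+1$.
\end{proposition}

\begin{example}
Let $n$ be large. The quartics with $r$ general triple points form a space of dimension
$$\binom{n+3}{4}-r\binom{n+1}{2}+\binom r2$$
as long as $r$ is below the smaller root of this polynomial, which is asymptotic to $\frac12\big(1-\sqrt{2/3}\big)n^2$. For larger $r$ there are none. The last term comes from the lines through pairs of points, and near the root it has the same order as the other two.
\end{example}

\begin{proposition}\label{whole}
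For $d\geq2$ and $\eps>0$ there is $n_1(d,\eps)$ such that, if $n\geq n_1(d,\eps)$ and at least $\eps n^d$ of the $d_i$ equal $d$, then the conclusions of Theorem~\ref{main} and Proposition~\ref{classes} hold in all degrees.
\end{proposition}

The proof has two halves. First we degenerate the powers so that they miss a fixed space $W_1\otimes\cdots\otimes W_D$ of monomials, and show that their relations behave like a general subspace up to an error $o(n^D)$ (Lemmas~\ref{pos}--\ref{trans}). Then we show that this approximate statement lets us smooth the degeneration with exactly maximal rank (Lemmas~\ref{box} and~\ref{absorb}).

\smallskip
{\bf Sources of the method.} The polynomial $q$ below is Shearer's polynomial~\cite{She}. Its role in multilinear dimension counts comes from the quantum Lov\'asz local lemma~\cite{SMLM}, and the slicing in Lemma~\ref{margin} adapts the proof by K.\,He, Q.\,Li, X.\,Sun and J.\,Zhang~\cite{HLSZ} that Shearer's bound is tight. Our use of Borel-fixed subspaces is in the spirit of M.\,Green's restriction theorem~\cite{Gr}, and the first-order smoothing is in the spirit of the Horace method~\cite{AH,AH2}.

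\section*{Proofs}

All constants may depend on $D$. A complex is \emph{acyclic} if its homology vanishes in positive degrees. An extension of acyclic complexes is acyclic. A \emph{term} of a Koszul complex is a basis element, that is, a set of forms together with a monomial.

Our parameter spaces are irreducible, and acyclicity and maximal rank are open conditions. So each such condition may be checked on one specialization, and finitely many conditions may be checked on different specializations. We also use the following form of Borel's fixed point theorem.

\begin{itemize}
\item[(B)] Let a product of general linear groups act on a polynomial ring, each factor on its own ordered set of variables. The orbit closure of any subspace of a graded piece contains a subspace spanned by monomials and closed under replacing a variable by an earlier one from the same set.
\end{itemize}

\step{Multilinear systems}
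Let $U$ be a set with $|U|\leq D$, and let $V_a$, $a\in U$, be vector spaces, called \emph{registers}. Put $V_T=\bigotimes_{a\in T}V_a$ and $n_T=\dim V_T$. A \emph{multilinear system} consists of $r_T$ decomposable tensors in $V_T$, the forms of \emph{type} $T$, for each nonempty $T\subseteq U$. Its complex is the part of multidegree $(1,\ldots,1)$ of the Koszul complex of these forms. The \emph{densities} are $p_T=r_T/n_T$. For $A\subseteq U$ put
$$q(A)=\sum(-1)^jp_{T_1}\cdots p_{T_j},$$
summed over all sets $\{T_1,\ldots,T_j\}$ of pairwise disjoint types in $A$. The Euler characteristic of the complex is $q(U)n_U$, and for $v\in A$
\begin{equation}\label{rec}
q(A)=q(A\sm v)-\sum_{v\in T\subseteq A}p_T\,q(A\sm T).
\end{equation}

\begin{lemma}\label{pos}
Suppose that $q(A)\geq0$ for all $A\subsetneq U$.

{\rm(a)} The value $q(A)$ does not increase when $A$ grows, and does not decrease when densities are lowered. Lowering $p_T$ by $p$ raises $q(U)$ by $p\,q(U\sm T)$.

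{\rm(b)} Let $2\leq d\leq|U|$ and $0<c\leq1$. If $p_T\geq c$ whenever $|T|=d$, and $q(U)\geq-c^D/(2D)$, then $q(A)\geq\gamma:=c^D/2$ for all $A\subsetneq U$.
\end{lemma}
\begin{proof}
Part (a) follows from \eqref{rec} and $\partial q(A)/\partial p_T=-q(A\sm T)$, by induction on $|A|$. For (b), put $\eps_0=c^D/(2D)$. If $|A|\geq d-1$, choose $v\notin A$ and a $d$-set $T$ with $v\in T\subseteq A\cup v$. Then \eqref{rec} gives $q(A)\geq c\,q(A\sm T)-\eps_0$. For smaller $A$ monotonicity gives $q(A)\geq c-\eps_0$. By induction $q(A)\geq c^{|A|}-|A|\eps_0$.
\end{proof}

Consequently the values $q(A)$, $A\subsetneq U$, stay positive when the densities vary continuously, as long as either $q(U)>0$ or the two inequalities assumed in (b) hold.

Our basic specialization is \emph{slicing} at $v\in U$. We \emph{attach} every form involving $v$ to a basis vector $x$ of $V_v$ by setting its $v$-factor equal to $x$. Forms attached to the same $x$ must have the same type, and there may be only one of them if the type is $\{v\}$. The complex then splits into a direct sum of \emph{slices}, one for each $x$. A slice carrying a form of type $\{v\}$ is exact. Any other slice is the complex of a system on $U\sm v$, made of the forms not involving $v$ and the attached forms with the factor $x$ removed.

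To attach the forms we give each $x$ a \emph{capacity} and each form a \emph{weight}. A form of type $\{v\}$ will use the whole capacity of its slice, and all other weights will be $o(1)$ as the dimensions grow. Suppose that all capacities are at least $\eta$ and that the total capacity exceeds the total weight by $\eta n_v$. Fill the slices one at a time, type by type, leaving unused capacity $\eta/2+o(1)$, and at least $\eta/2$, in each. At most $2^D$ slices are left partly filled, so for large dimensions all forms get attached.

\begin{lemma}\label{margin}
Let $\gamma>0$. If $q(A)\geq\gamma$ for all $A\subseteq U$ and all $n_a$ are large in terms of $\gamma$, then the general multilinear system is acyclic.
\end{lemma}
\begin{proof}
Use induction on $|U|$. Slice at $v$ with capacities $q(U\sm v)$, giving a form of type $T$ the weight $q(U\sm T)/n_{T\sm v}$. By \eqref{rec} we may take $\eta=\gamma$. In each slice that is not exact, the value of $q$ on $U\sm v$ is at least $\gamma/2$. Raising the density of the attached forms continuously from zero, Lemma~\ref{pos} gives the same bound on all subsets.
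\end{proof}

We need a sharper version in which some monomials are avoided and some terms are removed. Split each register into \emph{colours}, $V_a=V_{a,0}\oplus\cdots\oplus V_{a,m}$ with $1\leq m\leq D$, and take compatible bases. Assume that $V_a^+=\bigoplus_{j>0}V_{a,j}$ has dimension at most $\delta n_a$. Monomials in the variables of the $V_a^+$ are \emph{hub monomials}. Put $\bar h=\prod_a(\dim V_a^+/n_a)$.

Each form of type $T$ now has a \emph{pattern} $\pi\colon T\to\{0,\ldots,m\}$, and its $a$-factor is general in $V_{a,0}+V_{a,\pi(a)}$. A pattern is \emph{closed} if it takes the value $0$, \emph{simple} if it does so exactly once, and \emph{open} if it never does. Forms with closed patterns contain no hub monomial.

Some forms $f$ with pattern identically $0$ are \emph{tested}. For these we are given a set $O_f$ of hub monomials of $V_{U\sm T}$, and we delete the terms $f\otimes u$, $u\in O_f$, called \emph{tests}, from homological degree one. Put $\tau=\sum_f|O_f|/n_U$. In the situations below every form of type disjoint from that of a tested form is closed, so the remaining terms span a subcomplex. It is acyclic whenever the whole complex is.

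\begin{lemma}\label{tests}
For $c>0$ there is $\delta_0>0$ such that the following holds for $\delta\leq\delta_0$, $\eta>0$ and large dimensions. Let $2\leq d\leq|U|$ and $q(A)\geq0$ for $A\subsetneq U$. Suppose that on each $d$-set $T$ every simple pattern is carried by at least $c\,n_T$ untested forms. Then the complex with the tests deleted is acyclic in each of the following cases.

{\rm(O)} On some type $T_*$ every open pattern is carried by at least $c\,n_{T_*}$ untested forms, and all forms of other types are closed. Tested forms have type $T_*$, and occur only if $|T_*|=d-1$. Finally, $q(U)+\tau\geq\eta$.

{\rm(C)} All forms are closed, and tested forms have types of size $d$. On each type $T$ every simple pattern is carried by at least $c\,r_T-1/c$ untested forms. Finally, $q(U)+\tau-\bar h\geq\eta$.
\end{lemma}
\begin{proof}
We may decrease $c$ and $\eta$, and assume $c\leq D^{-D-1}$. A tested form of type $U$ with $O_f\neq\emptyset$ can simply be discarded, which does not change $q(U)+\tau$. After this $\tau\leq2^D\delta$, so Lemma~\ref{pos}(b) gives $q(A)\geq\gamma$ for $A\subsetneq U$. We use two observations.

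(i) A system whose values of $q$ are all bounded below by a positive constant depending only on $c$ is acyclic, for small $\delta$. Indeed, specialize all factors to colour $0$. The complex splits into complexes of subsystems whose densities are larger by a factor $1+O(\delta)$, and Lemma~\ref{margin} applies.

(ii) Let $Z$ be a quotient of $V_U$. Let $\Pi$ be the set of all simple, or of all open, patterns on $U$, and let $E$ be the span of all tensors with a pattern in $\Pi$. Consider general forms of type $U$ lying in $E$, at most $e:=\dim\operatorname{im}(E\to Z)$ in number, such that each pattern of $\Pi$ is carried by at least $c\,n_U$ of them. Then they are independent in $Z$. By Rado's theorem~\cite{Ra}, it suffices to check that for each subset of the forms, the tensors with their patterns span a subspace of $Z$ of dimension at least the size of the subset. This is clear if all patterns of $\Pi$ occur in it. Otherwise its size is at most $e-c\,n_U$, while the span contains the image of $\bigotimes_aV_{a,0}$, which has codimension at most $D\delta n_U$.

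We prove (O) first and then (C), each by induction on $|U|$.

\emph{Initial cases.} Suppose $T_*=U$ in (O). The system without its open forms is acyclic by (i), and (ii) applies to its cokernel. Next let $|U|=d$, either in (C) or in (O) with $T_*\neq U$. The system without the forms of type $U$ is acyclic by (i), also after deleting the tests. Let $Z$ be its cokernel, whose dimension is then the Euler characteristic. The simple patterns span the space $E$ of non-hub monomials. In (C) the image of $E$ in $Z$ has codimension $\bar hn_U$. In (O) the map $E\to Z$ is onto, because the open untested forms project onto $\bigotimes_{a\in T_*}V_a^+$. In both cases the assumed inequality allows us to apply (ii).

\emph{Induction step.} Now $|U|>d$. Slice at a register $v$, chosen outside $T_*$ in case (O). Give $x$ the capacity $q(U\sm v)+\tau_x-\bar h_x$. Here $\tau_xn_{U\sm v}$ is the number of tests $f\otimes xu$ on forms $f$ not involving $v$. The number $\bar h_x$ is $\prod_{a\neq v}(\dim V_a^+/n_a)$ if we are in case (C) and $x\in V_v^+$, and is zero otherwise. Give a form $f$ of type $T\ni v$ the weight
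$$\big(q(U\sm T)-|O_f|/n_{U\sm T}\big)\big/n_{T\sm v}.$$
The total capacity exceeds the total weight by at least $\eta n_v$. The unused capacity of a slice is the value of $q+\tau-\bar h_x$ for that slice. Capacities lie in $[\gamma/2,3]$ and the numerators of the weights in $[\gamma/2,1]$. So the attached density is $O(1/\gamma)$, and after the discarding described at the start every slice has $q(U\sm v)\geq-O(\delta/\gamma)$. By Lemma~\ref{pos} its values of $q$ on proper subsets are positive.

Fix a $d$-set $T_0\ni v$. Fill each slice $x$ of colour $j>0$ with untested forms of type $T_0$ having $\pi(v)=j$, using equally many for each simple pattern on $T_0\sm v$. There are enough such forms, since $\delta$ is small. This slice is again in the same case, (O) or (C), with the same $c$. The remaining forms go to slices of colour $0$, beginning with those of type $\{v\}$. There is room for these because $p_{\{v\}}\leq1-\gamma$.

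In case (O), specialize the forms attached to a slice of colour $0$ to the zero pattern. The slice is then again in case (O).

In case (C), list the remaining forms of each type $T$ so that, for each simple pattern vanishing at $v$, the untested forms with that pattern are evenly spaced. Attach them in this order. Consider a slice of colour $0$ with attached type $T\neq\{v\}$. Its only tests are on attached forms. If the attached weight is at most $\gamma/8$, then (i) applies. Otherwise every open pattern on $T\sm v$ is carried by untested forms of density at least a constant $c_*(c)>0$. The slice is then in case (O), with $T_*=T\sm v$ and the constant $\min(c,c_*)$.
\end{proof}

\step{From products to powers}
We now allow three kinds of registers, called \emph{linear}, \emph{free} and \emph{required}. A form of type $T$ is
$$f=\prod_{a\in T\ \mathrm{linear}}\ell_a\cdot\Big(\sum_{a\in T\ \mathrm{nonlinear}}\ell_a\Big)^{j},\qquad \ell_a\in V_a,$$
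where the \emph{exponent} $j$ is the number of nonlinear registers in $T$. No type may contain two required registers. A term \emph{meets} a register if the register occurs in the type of one of its forms or contains a variable of its monomial.

To define the complex of such a system in degree $e\leq D$, take the part of the Koszul complex of total degree $e$ and of degree one in each linear register. Then divide by the subcomplex spanned by the terms that fail to meet some required register.

Consider a list of $e$ registers containing each linear register exactly once and each required register at least once. Give a set of positions in the list the density $p_T$ if its entries are distinct and form the type $T$, and density zero otherwise. The system has \emph{margin} $\gamma$ if, for every such list, the resulting values of $q$ on all sets of positions are at least $\gamma$.

\begin{lemma}\label{few}
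Let $V_a$ and $R^{(1)},\ldots,R^{(D)}$ be distinct registers. For each set $L$ of indices $a$ and each $j\geq1$, take at most
$$\prod_{a\in L}\lfloor n_a/2^D\rfloor\cdot\binom{\lfloor\dim R^{(j)}/2^D\rfloor}{j}$$
general forms $\prod_{a\in L}\ell_a\cdot\rho^j$ with $\ell_a\in V_a$ and $\rho\in R^{(j)}$. Their Koszul complex is acyclic in degrees at most $D$.
\end{lemma}
\begin{proof}
Divide the variables into groups of size $2^D$. Give each form its own set of groups, one in each $V_a$, $a\in L$, and $j$ in $R^{(j)}$, and let its factors be general in those groups. Filter the complex by the set of groups that a term meets. A quotient of this filtration involves at most $D$ groups, and so at most $2^D$ forms. To check that it is acyclic we may specialize these forms to $\prod_av_a\cdot(w_1+\cdots+w_j)^j$, on pairwise disjoint sets of variables.

Filter once more, by the set of variables that a term meets. Each quotient is a tensor product of vector spaces and two-term complexes. The differential in such a complex is multiplication by one of the forms, followed by projection to the monomials divisible by all its variables. So it remains to see that, for $w=w_1+\cdots+w_j$ and $g\neq0$, the product $w^jg$ contains a monomial divisible by $w_1\cdots w_j$. Write $g=w^mg_0$ with $w\nmid g_0$. Then
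$$\partial_{w_1}\cdots\partial_{w_j}(w^jg)\equiv(m+j)\cdots(m+1)\,w^mg_0\not\equiv0\pmod{w^{m+1}}.\qedhere$$
\end{proof}

\begin{lemma}\label{split}
For $\eps,C>0$ there is $N$ such that the following holds for large dimensions. Consider a system in degree $e$ with at most $C$ registers. Let $V$ be a required register, and let all nonlinear registers have dimension at most $C\dim V$. Write $V=Y_1\oplus\cdots\oplus Y_N\oplus R$ with $\dim R=\lfloor\eps\dim V\rfloor$. Divide the forms involving $V$ into $N$ classes, each containing at most $2n_T/N$ forms of type $T$. Then the general system is acyclic, provided that the following general systems are.
\begin{itemize}
\item[(1)] For each $i$, the system in degree $e$ in which $V$ is replaced by the linear register $Y_i$, with the forms of class $i$.
\item[(2)] The systems in which $V$ is replaced by required registers $Y_i$, $i\in I$, with the forms of those classes. They are needed in degree $e$ when $|I|\geq2$, and in degrees less than $e$ for every $I$, including $I=\emptyset$.
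\item[(3)] The systems obtained by deleting $V$ and some number $l$ of linear registers, and shrinking the other linear registers by the factor $1-\eps$. They are needed in degrees less than $e-l$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $X$ be the complex of the forms not involving $V$, on the other registers. Split $R=R^{(1)}\oplus\cdots\oplus R^{(D)}$ evenly. Choose general subspaces $R_i^{(j)}\subset R^{(j)}$ of dimension $\lfloor\lambda N^{-1/j}\dim V\rfloor$, and put $R_i=\bigoplus_jR_i^{(j)}$. For a form $f$ of class $i$ and exponent $j$, specialize $\ell_V$ to $y+\rho$ with $y\in Y_i$ and $\rho\in R_i^{(j)}$. Define the \emph{height} of a term by counting $1/j$ for each variable of $R^{(j)}$ and $1$ for each form involving $V$. The differential does not increase the height, and the part of $f$ of height one is $\varphi_f=\prod_{a\ \mathrm{linear}}\ell_a\cdot\rho^j$. We choose $\lambda$ and then $N$ to obtain two properties.

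\emph{First, the complex on $R_i$ formed by $X$ and the $\varphi_f$ of class $i$ is acyclic in positive height and degree at most $e$.} The number of forms of class $i$ with exponent $j$ and a given set $L$ of linear registers is $O(n_L(\dim V)^j/N)$. So for $\lambda$ large, independently of $N$, Lemma~\ref{few} applies even if their linear factors are confined to subspaces of relative dimension $\eps$. Confine the forms of $X$ to complementary subspaces, and use the K\"unneth formula and (3).

\emph{Second, the spaces $H_i=\bigotimes_j\Sym^{e_j}R_i^{(j)}$, $1\leq i\leq N$, are independent in $H=\bigotimes_j\Sym^{e_j}R^{(j)}$ whenever $\sum e_j/j>1$ and $\sum e_j\leq D$.} We have $\dim H_i/\dim H=O(N^{-1-1/D!})$. So for large $N$ the space $H_1+\cdots+H_{i-1}$ has smaller dimension than the span of the monomials in the first halves of the $R^{(j)}$. Its degeneration by (B) therefore contains no monomial in the second halves. Hence it meets a general $H_i$ trivially.

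Let $C_i$ be the subcomplex in which all forms involving $V$ have class $i$ and all variables of $V$ lie in $Y_i\oplus R_i$. Filter the quotient by $\sum C_i$ according to the degree in $R$ and the set $I$ of classes and spaces $Y_i$ that occur in a term. The successive quotients are sums of complexes (2), because those with $|I|\leq1$ have positive degree in $R$. So it suffices to treat $\sum C_i$.

Let $N_i\subset C_i$ be spanned by the terms of height at most one that contain no form of class $i$ and no variable of $Y_i$. The complex $\sum N_i$ is a sum of copies of $X$ in lower degrees. By the second property, $\sum C_i/\sum N_i=\bigoplus C_i/N_i$.

In $C_i/N_i$, let $P$ be the subcomplex spanned by the terms of height less than one and by the terms with one form of class $i$ and no variable of $V$. Filter the quotient by $P$ according to the height. In height greater than one we get the complex of the first property tensored with $\Sym Y_i$. In height one we get it tensored with $\Sym^{>0}Y_i$. These are acyclic. Finally, the terms of $P$ with at least two variables of $V$ span copies of $X$ in lower degrees, and the quotient of $P$ by them is the complex (1).
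\end{proof}

A term that meets $V$ exactly once and contains no variable of $R$ belongs to a quotient of kind (1) in this proof. Hence the lemma remains valid if such terms are deleted as tests, both in the given system and in (1). It also remains valid in the presence of patterns, if $R$ and the subspaces used for the $\varphi_f$ have colour $0$.

\begin{lemma}\label{powers}
Let $\gamma,C>0$. A general system with margin $\gamma$ and at most $C$ registers is acyclic, if the dimensions are large and their ratios are at most $C$.
\end{lemma}
\begin{proof}
We use lexicographic induction, for all $\gamma$ and $C$ together, on four numbers: the degree $e$; the number of free registers; $e$ minus the number of linear and required registers; and the number of required registers. The complex is zero if the third number is negative. Forms that occur in no term may be discarded, and the others have density at most one.

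If there is a required register, apply Lemma~\ref{split} with equal classes, equal $\dim Y_i$ and small $\eps$. All systems in (1)--(3) come earlier. They have margin $\gamma/2$, since each of their lists becomes part of a list for the original system when the $Y_i$ are replaced by $V$, and the densities change by $O(\eps)+o(1)$.

If there is a free register $V$ but no required one, the complex is an extension of the complex with $V$ required by the complex with $V$ deleted. If all registers are linear, apply Lemma~\ref{margin}.
\end{proof}

\step{Relations as an almost general subspace}
Call an irreducible family of $\kappa$-dimensional subspaces $K$ of a vector space $\cE$ \emph{$\sigma$-transversal} if, for every quotient $\Xi$ of $\cE$ with $|\dim\Xi-\kappa|\geq\sigma$, the map $K\to\Xi$ has maximal rank for general $K$. If $\dim\Xi\leq\kappa-\sigma$, the kernels of these maps form a $\sigma$-transversal family in $\ker(\cE\to\Xi)$.

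Fix $2\leq d\leq D$ and $s=\delta n+O(1)$. We consider two families of forms $F$.

\begin{itemize}
\item[(M)] Multilinear systems on $D$ registers of dimension $n$, with $m=1$ and $\dim V_a^+=s$. Only types of size $d$ occur, all with the same number of forms. In each type at most $Cs^d$ forms are tested, and the others are spread evenly over the simple patterns. Put $H=\bigotimes_aV_a^+$. Let $\cE$ be the sum, over the tested forms, of the spaces $\bigotimes_{a\notin T}V_a^+$ of hub coefficients.

\item[(P)] Powers in $S$, where $S_1=W_0\oplus W_1\oplus\cdots\oplus W_D$ and $\dim W_j=s$ for $j>0$. There are $r_e$ powers $\ell^e$ for each $2\leq e\leq D$. For each $d$-set $T\subseteq\{1,\ldots,D\}$ we test $2s^d$ of the $d$-th powers; they have $\ell\in W_0$. The untested $e$-th powers are spread evenly over the $(e-1)$-sets $J\subset\{1,\ldots,D\}$, and have $\ell\in W_0\oplus\bigoplus_{j\in J}W_j$. Put $H=W_1\otimes\cdots\otimes W_D$, regarded as a quotient of $S_D$. Let $\cE$ be the sum, over the tested forms, of the spaces $\bigotimes_{j\notin T}W_j$, regarded as quotients of $S_{D-d}$.
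\end{itemize}

In (P), hub monomials are those in the variables of $W_1,\ldots,W_D$, and we call one \emph{rainbow} if its variables have distinct colours. We give every $e$-subset of a $D$-set the density $p_e=e!\,r_e/n^e$, and write $q_j$ for the value of $q$ on a $j$-set. Expanding the series that defines $\chi_j$ gives, for bounded densities,
\begin{equation}\label{chi}
j!\,\chi_j/n^j=q_j+O(1/n).
\end{equation}

In both settings, let $h=\dim H=s^D$, let $\chi$ be the Euler characteristic of the Koszul complex in degree $D$, and let $\mu_F$ be its last differential. The image of $\mu_F$ lies in the kernel of the projection to $H$. The space of terms of homological degree one projects onto $\cE$, and boundaries project to zero.

\begin{lemma}\label{trans}
For $c,C>0$ there is $\delta_0>0$ such that the following holds for $0<\delta\leq\delta_0$, $\eta>0$ and large $n$. Suppose that $q$ is nonnegative on proper subsets, that the types of size $d$ have density at least $c$, that $\dim\cE\geq2h$, and that $|\chi|\leq h/2$. Then for general $F$ the image of $\mu_F$ is the whole kernel of the projection to $H$, and the first homology embeds in $\cE$. Its images $K(F)$ have dimension $\kappa=h-\chi$ and form an $\eta n^D$-transversal family.
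\end{lemma}
\begin{proof}
For a quotient $\Xi$ of $\cE$, replace the space in homological degree one by the kernel of its map to $\Xi$, and call the resulting complex $C^\Xi$. Put $k=D-d$.

\emph{Step 1. If $\theta>0$ is fixed, $\chi\geq-h/2$ and $\chi+\dim\Xi-h\geq\theta n^D$, then $C^\Xi$ is acyclic for general $F$ and large $n$.} We use only the assumptions on $q$ and on the densities. The family of forms is invariant under scaling the variables and the tested forms. Degenerating $\ker(\cE\to\Xi)$ by this torus, we may assume that $C^\Xi$ is obtained by deleting $\dim\Xi$ terms. In setting (M) the claim is now Lemma~\ref{tests}(C).

In setting (P), choose $M$ large and $\eps$ small in terms of $\theta$, and then $N$ as in Lemma~\ref{split}. Divide the variables into registers
$$V_a=Y_{a,1}\oplus\cdots\oplus Y_{a,N}\oplus R_a,\qquad 1\leq a\leq M.$$
The $R_a$ consist of variables of $W_0$ and have relative dimension $\eps$. The other variables of $W_0$ are distributed evenly among the $Y_{a,i}$, and the hub variables are distributed among them independently at random. A \emph{fine type} is a set of spaces $Y_{a,i}$ with distinct indices $a$. A hub monomial is \emph{spread} if its variables lie in distinct registers $V_a$.

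For each squarefree hub monomial $\alpha$ of degree $d$ that is not rainbow, set aside an untested $d$-th power whose set $J$ contains the colours of $\alpha$. Specialize it to $(\ell_\alpha+t^{m_\alpha}w_\alpha)^d$. Here $\ell_\alpha\in W_0$, the form $w_\alpha$ is the sum of the variables of $\alpha$, and the $m_\alpha$ are distinct positive integers. This uses $O(\delta^dn^d)$ forms. Give each $\ell_\alpha$ and each tested form the zero pattern and an independent random fine type of size $d$. Spread the other $e$-th powers belonging to each $J$ evenly over the fine types of size $e$ and the simple patterns with values in $J\cup\{0\}$. For now, specialize each $\ell$ only to a sum of general elements, subject to its pattern, of the $e$ registers $V_a$ that its fine type meets.

The only spread hub monomials occurring in the forms are now the $\alpha$. Let $\omega$ be a spread hub monomial of degree $D$ that is not rainbow. Its coefficient in $\sum a_ff$ is $d!\sum_{\alpha\mid\omega}t^{dm_\alpha}a_\alpha[\omega/\alpha]$, where the bracket denotes a coefficient of the multiplier $a_\alpha$. Divide this coordinate by the lowest power of $t$ and let $t\to0$. It becomes one coefficient $a_\alpha[\omega/\alpha]$, with $\alpha$ depending only on $\omega$. So it suffices to prove acyclicity at $t=0$, with one additional test for each such $\omega$.

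It also suffices to use only some of the tests. Keep those $f\otimes u$ for which $u$ is spread and avoids the registers of $f$. Each of them lies in one \emph{block}, by which we mean a fine type of size $D$. The expected number of tests kept is
$$\dim\Xi+(Ds)^D/D!-h+O(n^D/M)+o(n^D),$$
and the expectation is the same in all blocks. Changing the position of one variable affects $O(n^{D-1})$ tests, and changing the type of one form affects $O(n^k)$. By the Efron--Stein inequality the number in each block has variance $o(n^{2D})$. The dimensions of the $Y_{a,i}$ and the numbers of forms of each fine type are concentrated in the same way. So we can fix a choice for which the multilinear system on every block has densities $p_e+O(1/M+\eps)+o(1)$, and by \eqref{chi} satisfies
$$q+\tau-\bar h=D!\,(\chi+\dim\Xi-h)/n^D+O(1/M+\eps)+o(1)\geq\theta/2 .$$
By Lemma~\ref{pos}(b) and Lemma~\ref{tests}(C), all these multilinear systems are acyclic.

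Regard $V_1,\ldots,V_M$ as free registers and treat them in turn. The complex is an extension of the complex with $V_a$ required by the complex with $V_a$ deleted. To the former apply Lemma~\ref{split}, with the classes given by the fine types. Following only deletions and systems of kind (1), we end with the blocks.

Every system of kind (2) or (3) that arises either has degree less than $D$, or has two required registers inside the same $V_a$. In the second case each list has two positions that lie in no common type, so a $d$-set has lost its density. By Lemma~\ref{pos}, all these systems have a margin that depends only on $c$, once $\delta$, $\eps$ and $1/M$ are small. Specialize their forms to $W_0$. This changes the densities by $O(\delta)$, and the hub variables then contribute only direct summands of lower degree. Lemma~\ref{powers} shows that these systems are acyclic, which completes Step~1.

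\emph{Step 2. If $\dim\Xi\leq\kappa-\eta n^D$, then the image of the last differential of $C^\Xi$ is the whole kernel of the projection to $H$.} Choose $\theta$ much smaller than $\eta$ and $\delta$. Remove untested forms of degree $d$ evenly, until $\chi+\dim\Xi-h$ lies between $\theta n^D$ and $2\theta n^D$. By Lemma~\ref{pos} and \eqref{chi}, each removal raises $\chi$ by an amount between two positive constant multiples of $n^k$. So we remove $O(\delta^Dn^d)$ forms, and at least a constant multiple of $\eta n^d$. Step~1 applies to the remaining forms, with $c/2$ in place of $c$. Their image $\cU$ therefore has codimension at most $2\theta n^D$ in the kernel of the projection to $H$.

Let $I^+$ be the span of the monomials containing a variable of colour $0$. In (M) it is that kernel. In (P) the kernel is $\cU+I^+$, because modulo $W_0$ the remaining untested $d$-th powers span all hub monomials of degree $d$ that are not rainbow. So it suffices to fill $I^+$, in which $\cU\cap I^+$ has codimension at most $2\theta n^D$.

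Degenerate $\cU\cap I^+$ by (B), with one general linear group for each colour in (P), and for each colour of each register in (M). Call a variable \emph{late} if it is among the last $\theta_1n$ of its set, where $\theta_1=2(2D!\,\theta)^{1/D}$. Every missing monomial of $I^+$ contains a late variable, since otherwise more than $2\theta n^D$ monomials would be missing. As $d\geq2$, it is divisible by a monomial of degree $d$ that contains both a late variable and a variable of colour $0$. There are $O(\theta_1n^d)$ such monomials. In (M), each of them is a form with a simple pattern. In (P), each is a linear combination of at most $2^d$ powers of linear forms in its own variables, and these involve at most $d-1$ positive colours. So for small $\theta$ the removed forms can be specialized to fill $I^+$. This proves Step~2.

We may assume $\eta n^D\leq h/2$. Step~1 for $\Xi=\cE$ shows that the higher homology vanishes and that the first homology embeds in $\cE$. Step~2 for $\Xi=0$ gives the image of $\mu_F$, and then $\dim K(F)=h-\chi$. For arbitrary $\Xi$, Step~1 gives injectivity of $K(F)\to\Xi$ and Step~2 gives surjectivity, in the required ranges.
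\end{proof}

\step{Removing the error}
Let $k\geq1$, let $\K^u$ be a tensor product of vector spaces, and put $\cT=\K^{u\nu}\otimes(\K^{\Lambda j})^{\otimes k}$. Consider the maps
\begin{equation}\label{beta}
\beta\colon\cT\to\bigoplus_{x=1}^m\K^u\otimes(\K^j)^{\otimes k},\qquad
\sum_ie_i\otimes z_i\mapsto\Big(\sum_iw_i(x)\,y_i\otimes\pi_x(z_i)\Big)_x .
\end{equation}
Here $y_i\in\K^u$ is decomposable, $w_i\in\K^m$, and $\pi_x$ is a tensor product of $k$ surjections $\K^{\Lambda j}\to\K^j$.

\begin{lemma}\label{box}
For $\eps>0$ there are $\Lambda$ and $\nu_0$ such that, for all $u,j,m$, all $\nu\geq\nu_0$ and every subspace $K\subseteq\cT$, a general $\beta$ is surjective on $K$ if $muj^k\leq\dim K-\eps\dim\cT$, and injective on $K$ if $muj^k\geq\dim K+\eps\dim\cT$.
\end{lemma}
\begin{proof}
The family of maps is invariant under scaling the $e_i$ and under $GL_{\Lambda j}^k$. So we may assume $K=\bigoplus_ie_i\otimes\langle\Delta_i\rangle$, where each $\Delta_i\subseteq\{1,\ldots,\Lambda j\}^k$ is closed under lowering coordinates. Divide this cube into $\Lambda^k$ cells of side $j$. If a cell meets $\Delta_i$, then its diagonal predecessor, if there is one, lies in $\Delta_i$. Hence at most $k\Lambda^{k-1}$ cells meet $\Delta_i$ without lying in it.

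Group the indices $i$ according to the set of cells that $\Delta_i$ contains and the set that it meets. There are at most $B=4^{\Lambda^k}$ groups. Let the $y_i$ be basis vectors, used evenly within each group. Each $\pi_x$ will be the projection to one cell.

Suppose a cell lies in $a$ of the $\Delta_i$. Assign $\max(0,\lfloor a/u\rfloor-B)$ indices $x$ to it. For each basis vector $y$, match these $x$ with distinct $i$ such that $y_i=y$ and $\Delta_i$ contains the cell. Put $w_i(x)=1$ for matched pairs, and $0$ otherwise. The map then reads disjoint sets of coordinates of $K$, so it is surjective on $K$.

Suppose instead that a cell meets $a$ of the $\Delta_i$. Assign $\lceil a/u\rceil+B$ indices $x$ to it. For each $y$, match all $i$ such that $y_i=y$ and $\Delta_i$ meets the cell with distinct $x$. Every coordinate of $K$ is then read, so the map is injective on $K$.

In both constructions the dimension of the target differs from $\dim K$ by at most $(k/\Lambda+(B+1)/\nu)\dim\cT$. Choose $\Lambda$ and then $\nu_0$ to make this at most $\eps\dim\cT$.
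\end{proof}

Let $W_1,\ldots,W_D$ have dimension $s$, and put $H=\bigotimes_aW_a$ and
$$\cG=\bigoplus_{|T|=d}\K^{2s^d}\otimes\bigotimes_{a\notin T}W_a .$$
A collection $G$ of $2s^d$ decomposable tensors of each type of size $d$ defines a multiplication map $\mu_G\colon\cG\to H$.

\begin{lemma}\label{absorb}
For $2\leq d\leq D$ there is $\eta>0$ such that the following holds for large $s$. Given an $\eta s^D$-transversal family in a space $\cE_0\oplus\cG$ and a quotient $\Xi_0$ of $\cE_0$, there are a member $K$ and a collection $G$ for which $K\to\Xi_0\oplus H$ has maximal rank.
\end{lemma}
\begin{proof}
If $\dim K$ differs from $\dim\Xi_0+s^D$ by at least $\eta s^D$, take any $G$ with $\mu_G$ surjective. Otherwise replace $K$ by a general subspace of it, or a general space containing it, of dimension exactly $\dim\Xi_0+s^D$. The new family is $2\eta s^D$-transversal, and we must make the map bijective. We use induction on $D$.

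Let $D=d$ and $\eta=1/2$. The kernel of $K\to\Xi_0$ has dimension $s^d$ and embeds in $\cG=\K^{2s^d}$. Choose $s^d$ coordinates onto which it projects isomorphically. Take the corresponding forms to be the monomials of $H$, and the others to be zero.

Now let $k=D-d\geq1$. We first fill all of $H$ except a quotient $W_1\otimes Q$, in such a way that the unused part of $K$ does not depend on the position of $Q$. We then fill $W_1\otimes Q$ by Lemma~\ref{box}.

\emph{The shape of $Q$.} Take $\Lambda$ and $\nu_0\geq6\cdot4^D$ from Lemma~\ref{box} with $\eps=4^{-D}$. Let $\delta$ be small and $s'=\lfloor\delta s\rfloor$. For $a\geq2$ write $W_a=W_{a,0}\oplus W_a'\oplus W_a''$, where the last two summands have dimension $s'$. Let $l$ be the largest integer with $2\nu_0\Lambda^k4^l\leq s'$, and put
$$j_i=4^{l-i},\qquad B_i=\nu_0\Lambda^kj_i^{D-1}\qquad(0\leq i\leq l).$$
Thus $B_0$ is at least a constant multiple of $s^{D-1}$, and at most $(s')^{D-1}$.

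Consider setting (M) on the $D-1$ registers $W_2,\ldots,W_D$, with $W_a^+=W_a'\oplus W_a''$ and with $4D(2s')^d$ tested forms of each type. Increase the number of forms of each type from zero until the Euler characteristic $\chi$ lies in $[B_0/3,B_0/2]$. This is possible because the steps are $O(s^{k-1})$. By Lemma~\ref{pos}, the values of $q$ are positive at this point, and the density is at most one. It is also bounded below independently of $\delta$, since $q$ is small on the full set. So Lemma~\ref{trans} applies. Denote the forms of this system by $F$, and the subspaces given by that lemma by $K(F)$.

Put $b_0=\chi$, and for $i<l$ choose integers $m_i\geq0$ such that
$$b_{i+1}:=b_i-m_ij_i^{D-2}\in[B_{i+1}/3,B_{i+1}/2].$$
Put $m_l=b_l$. Then $\sum m_i\leq\nu_0\Lambda^k\sum j_i\leq s'$. So we can put $m_i$ basis vectors $x$ of $W_2'$ at \emph{level} $i$ and set $j(x)=j_i$ for them. Set $j(x)=0$ for the other basis vectors. Any choice of surjections $\pi_{x,a}\colon W_a'\to\K^{j(x)}$, for $3\leq a\leq D$, defines a quotient
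$$Q=\bigoplus_xx\otimes(\K^{j(x)})^{\otimes(D-2)}$$
of $\bigotimes_{a\geq2}W_a'$, and $\dim Q=\chi$. We parametrize each $\pi_{x,a}$ by an element of $GL(W_a')$, followed by a fixed coordinate projection.

\emph{Filling the complement of $Q$.} Put $H''=\bigotimes_{a\geq2}W_a''$, and let $I$ be the kernel of the projection of $\bigotimes_{a\geq2}W_a^+$ to $H''\oplus Q$. The space $I$ is spanned by the hub multiples of the following decomposable tensors $G_1$ of degree $d$. Take all hub monomials that involve both a $W'$-variable and a $W''$-variable. Take also the products of $x$, a basis vector of $\ker\pi_{x,a}$, and $W'$-variables from $d-2$ further registers.

Assign the tensors $G_1$ to distinct tested forms of $F$ of the same types. Assign to further tested forms a collection $G_2$ of $2(s')^d$ decomposable tensors of each type on the $W_a''$. Apply the induction hypothesis to the family $K(F)$, with the quotient $I$ given by $G_1$. Since $\dim K(F)=(2s')^{D-1}-\chi=\dim I+\dim H''$, we find $F$ and $G_2$ for which
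\begin{equation}\label{iso}
K(F)\to I\oplus H''\quad\text{is bijective.}
\end{equation}
This is an open condition. Fix such an $F$. Then \eqref{iso} holds for general $(\pi,G_2)$.

Let $\cE'$ be the space in homological degree one of the complex of $F$, and let $Z\subset\cE'$ be the space of boundaries. The forms of $F$ will be among the forms $G$, so $W_1\otimes\cE'$ is a direct summand of $\cG$. We have $\dim\cE'/Z=s^{D-1}-\chi$. Put
$$K_0=\ker\big(K\to\Xi_0\oplus(W_1\otimes\cE'/Z)\big).$$
Choose $\eta$ so that $2\eta s^D\leq sB_0/4$. Then the $K_0$ form an $sB_0/4$-transversal family of dimension $sb_0$. This family \emph{does not depend on $\pi$}.

\emph{Filling $W_1\otimes Q$.} We use forms $G_3$ of type $\{1,\ldots,d\}$, with factors in $W_1$, $W_2',\ldots,W_d'$. They have not been used so far. We claim that the map $K_0\to W_1\otimes Q$ that they define is injective for some $K$, $\pi$ and $G_3$, and hence for general ones.

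We treat the levels in turn, each with new forms whose second factors are supported on that level. Suppose that the common kernels $K_i$ of the levels below $i$ form an $sB_i/4$-transversal family of dimension $sb_i$. Let $i<l$, and put $j=j_i$, $u=sj^{d-2}$ and $\nu=\nu_0j$. Take $u\nu$ new forms, and project their coefficients to $\Lambda j$ coordinates in each of $W'_{d+1},\ldots,W'_D$. This gives a quotient $\cT$ as in Lemma~\ref{box}, of dimension $sB_i$. The general $K_i$ embeds in $\cT$, because $sb_i+sB_i/4\leq sB_i$.

For $x$ at level $i$, let $\pi_{x,3},\ldots,\pi_{x,d}$ be fixed coordinate projections, and let the other $\pi_{x,a}$ factor through the chosen coordinates. Then the maps from $\cT$ to the level $i$ part of $W_1\otimes Q$ are exactly the maps $\beta$ of \eqref{beta}, with $m=m_i$ and $\K^u=W_1\otimes(\K^j)^{\otimes(d-2)}$. Their target has dimension $s(b_i-b_{i+1})$, and the error in Lemma~\ref{box} is
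$$\eps\dim\cT=sB_{i+1}/4=:\sigma .$$
Since $sb_{i+1}\geq\sigma$, a general $\beta$ is surjective on $K_i$. Its kernel $K_{i+1}$ has dimension $sb_{i+1}$.

The family of these kernels is $\sigma$-transversal. To see this it is enough to consider quotients $\Xi$ of dimension at most $sb_{i+1}+\sigma+1$. This number is at most $sB_i/12\leq sb_i-sB_i/4$, so the general $K_i$ maps onto $\Xi$. Apply Lemma~\ref{box} to $\ker(K_i\to\Xi)\subseteq\cT$. If $\dim\Xi\leq sb_{i+1}-\sigma$, then $\beta$ is surjective on this kernel, so $K_{i+1}$ maps onto $\Xi$. If $\dim\Xi\geq sb_{i+1}+\sigma$, then $\beta$ is injective on it, so $K_{i+1}$ embeds in $\Xi$.

At level $l$ we have $j_l=1$. Take $sB_l$ new forms and a single coordinate of the coefficient of each, the same for all of them. By transversality $K_l$ embeds in the resulting space $\K^{sB_l}$. Choose $sb_l$ of the forms onto whose coordinates it projects isomorphically. Let all $\pi_{x,a}$ at this level be the corresponding coordinate functions. Send the chosen forms to the $sb_l$ basis vectors $y\otimes x$, with $y\in W_1$ and $x$ at level $l$, and set the other forms equal to zero. This map is bijective on $K_l$. In total we have used at most $2s\nu_0j_0^{d-1}+sB_l\leq2s^d$ forms, and the claim follows.

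\emph{Conclusion.} Choose $K$, $\pi$, $G_2$ and $G_3$ satisfying both \eqref{iso} and the claim. Define a collection $G(t)$ as follows. A tested form $\bigotimes\ell_a$ of $F$ to which we assigned a tensor $\bigotimes\ell_a^+$ from $G_1$ is replaced by $\bigotimes(\ell_a+t\ell_a^+)$. If the tensor is from $G_2$, use $t^2$ instead of $t$. Keep the other forms of $F$, add the forms $t^{3d}G_3$, and set all remaining forms equal to zero.

Decompose $H$ as the tensor product of $W_1$ with the sum of four spaces: the span of the non-hub monomials, $I$, $H''$, and a complement isomorphic to $Q$ inside $\bigotimes_{a\geq2}W_a'$. Divide the four components of $\mu_{G(t)}$ by $1$, $t^d$, $t^{2d}$ and $t^{3d}$. As $t\to0$ they tend to the maps defined by $F$, $G_1$, $G_2$ and $G_3$ respectively.

Let $z\in K$ vanish in $\Xi_0$ and under the four limit maps. By \eqref{iso}, the first three force the component of $z$ in $W_1\otimes\cE'$ to lie in $W_1\otimes Z$. Thus $z\in K_0$, and the fourth map gives $z=0$. So $K\to\Xi_0\oplus H$ is bijective for general $t$.
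\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{main}]
We use induction on $D$, the case $D\leq1$ being trivial. Powers of exponent greater than $D$ play no role. If $\chi_j\leq0$ for some $j<D$, then the quotient vanishes in degree $j$, and hence in degree $D$. So assume $\chi_j>0$ for all $j<D$. By Fr\"oberg's inequality it remains to show that the quotient has dimension at most $\max(\chi_D,0)$ in degree $D$.

Removing a form of degree $e$ raises $\chi_j$ by the new value of $\chi_{j-e}$. Hence the $\chi_j$ with $j<D$ stay positive, and $\chi_D$ rises by at most $n^{D-2}$. If $\chi_D<0$, remove forms for as long as $\chi_D$ stays nonpositive. It suffices to treat the smaller collection, so we may assume $\chi_D\geq-n^{D-2}$.

Suppose that there are counterexamples with $n\to\infty$. The densities $p_e=e!\,r_e/n^e$ are bounded, because $\chi_e\leq\dim S_e-r_e$ for $e\leq D$. Pass to a subsequence along which they converge. By \eqref{chi}, the limiting values satisfy $q_j\geq0$ for $j\leq D$.

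Suppose first that $q_D>0$ in the limit. Divide the variables into $M$ equal free registers. Spread the $e$-th powers evenly over the types of size $e$, with each $\ell$ general in the sum of the registers of its type. By Lemma~\ref{pos}, this system has margin $q_D/2$ for large $M$. By Lemma~\ref{powers} it is acyclic, so the quotient has dimension $\chi_D$ in degree $D$.

Now suppose that $q_D=0$ in the limit. Then some $p_d$ has a positive limit. By Lemma~\ref{pos}(b), the $q_j$ with $j<D$ are bounded below by a positive constant, and by \eqref{chi} we have $\chi_D=o(n^D)$. So Lemma~\ref{trans} applies in setting (P), for a small fixed $\delta$, and there $\cE=\cG$. By Lemma~\ref{absorb} with $\cE_0=0$, there are $F$ and $G$ such that $\mu_G$ has rank $\min(h-\chi_D,h)$ on $K(F)$.

For each tensor $\bigotimes_{j\in T}\ell_j^+$ of $G$, replace the corresponding tested power $\ell^d$ by
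$$\Big(\ell+t\sum_{j\in T}\ell_j^+\Big)^d .$$
The component in $H$ of the new multiplication map is $d!\,t^d\mu_G$. The complementary component tends to $\mu_F$, which has rank $\dim S_D-h$ and whose kernel projects onto $K(F)$. So for general $t$ the ideal has dimension at least $\dim S_D-h+\min(h-\chi_D,h)$ in degree $D$. The quotient therefore has dimension at most $\max(\chi_D,0)$.

In both cases we contradict the choice of the sequence, and the theorem follows.
\end{proof}

\begin{proof}[\bf Proof of Proposition~\ref{classes}]
The closure of the $GL_n$-orbit of a nonzero form of degree $d_i$ contains all $d_i$-th powers of linear forms. By semicontinuity and Theorem~\ref{main}, the Hilbert function is at most $\chi_j^+$ for $j\leq D$. Fr\"oberg's lexicographic inequality gives equality.
\end{proof}

\begin{proof}[\bf Proof of Proposition~\ref{fat}]
By \cite{EI}, this space of forms is dual to the component of degree $D$ of $S/(\ell_1^{D-m_1+1},\ldots,\ell_r^{D-m_r+1})$, where the $\ell_i$ correspond to the points. Apply Theorem~\ref{main}.
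\end{proof}

\begin{proof}[\bf Proof of Proposition~\ref{whole}]
Divide the variables into $M$ nearly equal groups, where $M$ depends only on $d$ and $\eps$ and is large enough that the forms of degree $d$ in the individual groups span a space of dimension at most $\eps n^d$. This space is spanned by $d$-th powers, and it generates all forms of degree $D=(d-1)M+1$. So the general quotient vanishes in degree $D$. For large $n$, Theorem~\ref{main} and Proposition~\ref{classes} give the Hilbert function up to degree $D$, and in particular $\chi_D^+=0$. In higher degrees both sides are zero.
\end{proof}

\end{document}
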